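\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ht}{H_{\mathrm{top}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\red}{red}

\title{The top homology of automorphism groups\\ of free groups with boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
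\maketitle

\begin{abstract}
Let $A_{n,k}$ be the group of automorphisms of a free group with $k$ boundaries, and let $N=n+k$. We show that for all but finitely many pairs $(n,k)$ the virtual cohomological dimension of $A_{n,k}$ is attained by homology with constant rational coefficients. The Betti number in this degree is $N!\exp(O(N))$ in general, and $N!\exp(o(N))$ when $k=o(N)$. The top rational Betti numbers of $\Aut(F_n)$ and of $\Out(F_n)$ are both equal to $n!$ up to a subexponential factor.
\end{abstract}

\section{Introduction}

The group $A_{n,k}$ of automorphisms of a free group with $k$ boundaries plays for graphs the role that the mapping class group of a bordered surface plays for surfaces. For $k=0$ it is $\Aut(F_n)$, and for $n=0$ it is a central extension of the pure symmetric automorphism group of $F_k$. Jensen and Wahl \cite{JW} built a contractible complex $L_{n,k}$ with a proper cocompact action of $A_{n,k}$, and showed that
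$$2n+2k-1\le \vcd(A_{n,k})\le 2n+3k-2\qquad (k\ge1).$$
The lower value is the correct one, by a theorem of Bux, Charney and Vogtmann \cite{BCV}; see \cite{DSW} for more general results.

The virtual cohomological dimension is the last degree in which a torsion-free subgroup of finite index has cohomology with some coefficients. It need not be detected by the group itself with constant rational coefficients, and for mapping class groups of closed surfaces it is not \cite{CFP,MSS1}. We study the number
$$b(n,k)=\dim H_{\vcd(A_{n,k})}(A_{n,k};\Q),$$
which is also a Betti number of the finite complex $L_{n,k}/A_{n,k}$.

Jensen, McCammond and Meier \cite{JMM} computed the cohomology of the pure symmetric automorphism groups, and their result gives $b(0,k)=k^{k-1}$. At the other end of the family, the standard maximal abelian subgroup of $\Aut(F_n)$ supports no rational homology of positive degree \cite{CHKV}. Bartholdi \cite{Ba} found a top-dimensional class for $\Out(F_7)$ by computer. These calculations have since been extended to $\Aut(F_7)$, to $\Out(F_8)$ and to the top degree of $\Out(F_9)$ \cite{BW,GVW}. For large rank, Borinsky and Vogtmann \cite{BV} proved that the alternating sum of the Betti numbers of $\Out(F_n)$ is asymptotic to $-\mathrm e^{-1/4}(n/\mathrm e)^n/(n\log n)^2$. Their theorem does not say which odd degrees carry this homology.

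In this paper we show that $b(n,k)\neq0$ as soon as $k\ge2$ or $n$ is large, and that then
$$\log b(n,k)=\log N!+O\big(N^{2/3}\log^3N+k\log(2N/k)\big),\qquad N=n+k,$$
uniformly in $n$ and $k$. We also prove the corresponding estimate for $\Out(F_n)$ (Theorem~\ref{main}). In particular, for every fixed $k\ge0$,
$$\lim_{n\to\infty}\frac{b(n,k)^{1/n}}{n}
=\lim_{n\to\infty}\frac{\big(\dim H_{2n-3}(\Out(F_n);\Q)\big)^{1/n}}{n}=\frac1{\mathrm e}.$$
So the top Betti number of $\Out(F_n)$ alone has the size of the Euler characteristic, up to a subexponential factor. We do not decide whether this factor is polynomial. Nor do we determine the finitely many pairs with $b(n,k)=0$, or the exponential rate when $k$ is proportional to $N$.

The proof uses Kontsevich's description of the homology of $\Out(F_n)$ by symplectic derivations of a free Lie algebra \cite{Ko,CoV}. Top cycles give functions on chord diagrams. The simplest relations among them reduce the diagrams to a set of size roughly $n!$, a variant of the matchings without left nestings counted by Claesson and Linusson \cite{CL}. This gives the upper bound. For the lower bound, we construct roughly $n!$ invariants of tuples of formal based loops, using the Fox pairing of Massuyeau and Turaev \cite{MT}. When there are many loops, a counting argument shows that most of these invariants have small degree with respect to conjugation, so their leading terms are conjugation invariant. We then eliminate the loops one at a time, until only one is left. The first invariants of a single loop that we use are formal versions of the moments of Turaev's polynomial for virtual strings \cite{Tu}. The final passage to cycles is a graph version of the Enomoto--Satoh trace \cite{ES}. Morita, Sakasai and Suzuki \cite{MSS2} observed that Bartholdi's class factors through this trace.

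Section~\ref{groups} states the main theorem and compares the groups for different $k$. Section~\ref{chords} counts chord diagrams. Sections~\ref{based} and \ref{single} construct the invariants. The upper bounds are proved in Section~\ref{upper} and the lower bounds in Section~\ref{lower}.

\section{The groups $A_{n,k}$}\label{groups}

Attach $k$ circles by stems to the basepoint of a wedge of $n$ circles. The group $A_{n,k}$ consists of the components of the space of self homotopy equivalences of this graph which fix the basepoint and the $k$ circles pointwise. Write the fundamental group as $F_{n+k}=\langle x_1,\dots,x_n,y_1,\dots,y_k\rangle$. Let $A_n^k\le\Aut(F_{n+k})$ and $O_n^k\le\Out(F_{n+k})$ be the subgroups which fix the conjugacy class of each $y_j$. We assume throughout that $N=n+k\ge2$. There are extensions
\begin{equation}\label{ext}
1\to\Z^k\to A_{n,k}\to A_n^k\to1,\qquad 1\to F_{n+k}\to A_n^k\to O_n^k\to1,
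\end{equation}
of which the first is central \cite[Section~2]{JW}.

We have $\vcd(O_n^0)=2n-3$ and $\vcd(A_n^0)=2n-2$ by \cite{CV}, and $\vcd(O_n^k)=2n+k-2$ for $k\ge1$ by \cite{BCV}. With \eqref{ext} and the lower bound of Jensen and Wahl, this gives $\vcd(A_n^k)=2n+k-1$ and $\vcd(A_{n,k})=2n+2k-1$ for $k\ge1$. We write $\Ht$ for homology in the virtual cohomological dimension, with coefficients in $\Q$ unless others are shown. Put
$$b(n,k)=\dim\Ht(A_{n,k}),\qquad o(n,k)=\dim\Ht(O_n^k).$$

\begin{thm}\label{main}
There are constants $C$ and $n_0$ with the following properties.
\begin{enumerate}
\item If $k\ge2$ or $n\ge n_0$, then $b(n,k)\ne0$ and
$$\big|\log b(n,k)-\log N!\big|\le C\big(N^{2/3}\log^3N+k\log(2N/k)\big),$$
where the last term is zero when $k=0$.
\item If $n\ge n_0$, then $H_{2n-3}(\Out(F_n);\Q)\neq0$ and
$$\big|\log\dim H_{2n-3}(\Out(F_n);\Q)-\log n!\big|\le Cn^{2/3}\log^3n.$$
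\end{enumerate}
\end{thm}

The next proposition reduces the lower bound to the cases $k\le1$.

\begin{prop}\label{compare}
Let $H=H_1(F_{n+k};\Q)$.
\begin{enumerate}
\item $\Ht(A_{n,k})\cong\Ht(A_n^k)\cong\Ht(O_n^k;H)$.
\item $k\,o(n,k)\le b(n,k)\le o(n,k+1)$ for $k\ge1$.
\item $o(n,2)\ge1$ for all $n\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) is read off from the top corners of the spectral sequences of \eqref{ext}.

The $y_j$ span a trivial submodule $\Q^k\subset H$, and top homology is left exact on rational modules. This gives the first inequality in (2). Extending automorphisms by the identity on $y_{k+1}$ defines a map $A_n^k\to O_n^{k+1}$. It has a left inverse: choose a representative fixing $y_{k+1}$, and then kill $y_{k+1}$. The two groups have the same $\vcd$, so the second inequality follows.

For (3), the action on $H$ gives a map $O_n^2\to\operatorname{Hom}(\Z^n,\Z^2)\rtimes\GL_n(\Z)$. Its first coordinate is a $1$-cocycle with values in $\Q^{2n}$. The action on $\Lambda^{2n}\Q^{2n}$ is by the square of the determinant, hence trivial. So the $2n$-th cup power of the cocycle gives a class in $H^{2n}(O_n^2;\Q)$. This class is nonzero on the subgroup $\Z^{2n}$ of automorphisms $x_i\mapsto y_1^{a_i}x_iy_2^{b_i}$.
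\end{proof}

\section{Chord diagrams}\label{chords}

Let $(V,\omega)$ be a finite-dimensional symplectic vector space over $\Q$, with symplectic basis $p_i,q_i$, where $\omega(p_i,q_i)=1$. Let $T$ be its tensor algebra, viewed as a Hopf algebra with $V$ primitive, and let $\cL\subset T$ be the free Lie algebra on $V$.

A \emph{chord diagram} of degree $d$ on $s$ \emph{strands} consists of $s$ linearly ordered sets, possibly empty, with $2d$ elements in total, and a perfect matching of these elements. We write the strands one after another from left to right. When $\dim V\ge2d$, we view a diagram as an element of $T^{\otimes s}$ by writing $p_i$ and $q_i$ at the left and right ends of the $i$th chord. A diagram also defines a contraction $T^{\otimes s}\to\Q$. It applies $\omega$ along each chord, and vanishes on tuples of words of other lengths.

A \emph{form} of degree $d$ on $s$ strands is a linear combination of these contractions. Its coefficients are its values on the diagrams, so a form is the same as a function on diagrams. By the first fundamental theorem of invariant theory, it is also the same as a family of $\Sp(V)$-invariant linear functions on the part of $T^{\otimes s}$ with $2d$ letters, compatible with symplectic inclusions.

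Let $h$ be a planar trivalent tree with at least three leaves, labelled in cyclic order by $l_0,l_1,\ldots\in V$. Rooting $h$ at $l_i$ gives a Lie monomial $h_i$ in the letters $l_{i+1},\dots,l_{i-1}$. Define a derivation $D_h$ of $T$ by
$$D_h(v)=\sum_i\omega(l_i,v)\,h_i\qquad(v\in V).$$
It preserves $\cL$ and commutes with the coproduct. Derivations act on $T^{\otimes s}$ by the Leibniz rule.

\begin{defn}
Let $\cB(d,s)$ be the space of forms $f$ of degree $d$ on $s$ strands such that $f\circ D_h=0$ for all $V$ and $h$. Let $\cC(d,s)\subset\cB(d,s)$ be the subspace where also $f\circ\ad_v=0$ for all $v\in V$. Put $R_d=\cC(d,1)$.
\end{defn}

Taking for $h$ the tripod labelled $p_1,p_2,p_3$, we see that every $f\in\cB(d,s)$ satisfies the \emph{tripod relations}
\begin{equation}\label{tripod}
f\big(U[p_2,p_3]Xq_2Yq_3Z+Uq_1X[p_3,p_1]Yq_3Z+Uq_1Xq_2Y[p_1,p_2]Z\big)=0.
\end{equation}
Here $U,X,Y,Z$ contain the ends of the other chords and the tensor signs between strands. Let $t(d,s)$ be the dimension of the space of all forms which satisfy these relations.

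Call a chord \emph{short} if its ends lie on one strand and only left ends lie between them. Cut the strands at all right ends, and at the left ends of short chords. The pieces between the cuts are the \emph{gaps}. They may be empty, and they consist of left ends of chords which are not short. A diagram is \emph{reduced} if in each gap the left ends occur in the same order as the corresponding right ends. Let $\red_m(d,s)$ be the number of reduced diagrams whose last strand has at least $2m$ letters.

\begin{lem}\label{reduce}
Suppose that $f$ satisfies the tripod relations and vanishes on the reduced diagrams whose last strand has at least $2m$ letters. Then $f$ vanishes on all diagrams whose last strand has at least $2m$ letters. In particular $t(d,s)\le\red_0(d,s)$.
\end{lem}

\begin{proof}
The \emph{pattern} of a diagram is the binary word with a $1$ for each left end and a $0$ for each right end or tensor sign. Order patterns lexicographically. Exchanging two adjacent letters of a gap changes neither the pattern nor the set of short chords. The difference of the two diagrams is, up to sign, the first term of a relation \eqref{tripod}. As neither chord is short, the pattern of $X$ begins with $1^j0$ for some $j\ge0$. So after $U$ the first term has pattern $1^{j+2}0\cdots$, and the other terms have pattern $1^{j+1}0\cdots$. The other terms thus have smaller patterns. Their last strands are at least as long, since the commutator has moved to the right. The lemma follows by induction on the pattern.
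\end{proof}

Given a positive integer $z$, write $P(M)=z(z+1)\cdots(z+M-1)$.

\begin{lem}\label{count}
For $1\le z\le M$ and $m\ge0$,
$$\sum_{d+s=M}z^s\red_m(d,s)\le P(M)\exp\Big(\frac{7M}{z}-\frac{mz}{3M}\Big).$$
\end{lem}

\begin{proof}
A diagram with $j$ short chords has $M+j<2M$ gaps, which we number from $0$. There are three possibilities for what precedes gap $r$. It may be the beginning of a strand, which has weight $z$. It may be the right end of a chord which is not short, and then there are at most $r$ choices for the gap containing its left end. Finally, the two ends of a short chord precede two consecutive gaps $r$ and $r+1$. These data determine a reduced diagram.

So each gap contributes a factor of at most $r+z$, except that a short chord replaces $(r+z)(r+1+z)$ by $1$. Note that
$$\sum_{r\ge0}\frac1{(r+z)(r+1+z)}=\frac1z.$$
The last strand contains at least $m$ right ends, so none of the last $m$ gaps begins a strand. For at least $m-2j$ of them, this replaces $r+z$ by $r\le\beta(r+z)$, where $\beta=2M/(2M+z)$. The sum is therefore at most
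$$\sum_{j<M}P(M+j)\frac{\beta^{m-2j}}{z^j\,j!}\le P(M)\,\beta^m\exp\Big(\frac{3M}{z\beta^2}\Big).$$
Now use $2/3\le\beta\le\exp(-z/(3M))$.
\end{proof}

Take $m=0$ and $M=d+s\ge2$, and use $P(M)\le M!\,(2\mathrm eM/z)^z$. The choices $z=s+\lfloor\sqrt d\rfloor$ and $z=\lceil\sqrt M\rceil$ give, respectively,
\begin{align}
\log t(d,s)&\le\log d!+O\big(\sqrt d\log M+s\log(2M/s)\big),\label{t1}\\
\log t(d,s)&\le\log M!-\tfrac s2\log M+O\big(\sqrt M\log M\big).\label{t2}
\end{align}

\section{Invariants of based loops}\label{based}

In this section we find many elements of $\cC(d,s)$ when the number of strands is allowed to grow.

\begin{thm}\label{many}
Let $M$ be large, $z=\lceil M^{2/3}\rceil$ and $m=\lceil10z\log M\rceil$. There is a $d$ with $M-m\le d\le M$ such that
$$\log\dim\cC(d,3m)\ge\log M!-O(m\log M).$$
\end{thm}

We use the pairing of \cite{MT} which contracts the last letter of one word with the first letter of another:
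$$(av)\bullet(v'b)=\omega(v,v')\,ab,\qquad 1\bullet a=a\bullet1=0\qquad(a,b\in T,\ v,v'\in V).$$
If $\epsilon$ denotes the counit, then
\begin{equation}\label{fox}
(ab)\bullet c=a(b\bullet c)+\epsilon(b)\,a\bullet c,\qquad a\bullet(bc)=(a\bullet b)c+\epsilon(b)\,a\bullet c.
\end{equation}

\begin{lem}\label{equiv}
$D_h(a\bullet b)=D_ha\bullet b+a\bullet D_hb$.
\end{lem}

\begin{proof}
Summing the Jacobi identity over the vertices of $h$ gives $\sum_i[l_i,h_i]=0$. So $\eta=\sum l_ih_i=\sum h_il_i$ satisfies $D_hv=\eta\bullet v=-v\bullet\eta$ for $v\in V$. Hence
$$D_hv\bullet v'+v\bullet D_hv'=-(v\bullet\eta)\bullet v'+v\bullet(\eta\bullet v')=0.$$
This is the lemma for letters. The general case follows from the Leibniz rule and \eqref{fox}.
\end{proof}

A \emph{code} $a$ of length $M$ consists of a subset of $\{0,\dots,M-1\}$ containing $0$, whose elements are called \emph{breaks}, and an integer $0\le a_r<\rho(r)$ for each $r$ which is not a break. Here $\rho(r)$ is the last break before $r$. A \emph{block} is a break together with the numbers between it and the next break.

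\begin{prop}\label{codes}
The dimension of $\cB(M-s,s)$ is at least the number of codes of length $M$ with $s$ breaks.
\end{prop}

\begin{proof}
Each code $a$ defines a form $f_a$ as follows. Number the factors of $T^{\otimes M}$ from $0$ and call them slots. Put the $j$th argument of $f_a$ in the slot of the $j$th break, and $1$ in the other slots. Now take the non-breaks $r$ in increasing order. At step $r$, apply the coproduct to slots $a_r$ and $r-1$, obtaining $\sum w'\otimes w''$ and $\sum\tilde w'\otimes\tilde w''$. Leave $w'$ and $\tilde w'$ in place and put $w''\bullet\tilde w''$ in slot $r$. At the end apply the counit to every slot. By Lemma~\ref{equiv}, $f_a\in\cB(M-s,s)$.

On a chord diagram, $f_a$ is a signed count of runs of this process. Step $r$ of a run deletes one chord, and moves to slot $r$ some letters which precede its end in slot $a_r$ and some letters which follow its end in slot $r-1$.

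Each code $b$ also defines a diagram $w_b$. Let $O_i$ be the product of the $p_r$ with $b_r=i$, in increasing order of $r$. The block $\{i,\dots,i'\}$ gives the strand
$$O_i\,q_{i+1}\,O_{i+1}\cdots q_{i'}\,O_{i'}.$$
We show that the matrix $f_a(w_b)$ is triangular with ones on the diagonal.

Consider a run of $a$ on $w_b$. Letters only move to higher slots. So the steps in the first $j$ blocks delete chords lying on the first $j$ strands. Hence each break of $a$ is at most the corresponding break of $b$, and it suffices to treat codes with the same breaks.

In that case the steps of the $j$th block delete exactly the chords whose right end is on strand $j$. At such a step, slot $a_r$ contains only letters from earlier strands. So the right end is taken from slot $r-1$, and the sign is positive. The letters of strand $j$ which reach slot $r$ lie to the right of the deleted letter. The right ends are therefore deleted from left to right, and step $r$ deletes $p_r$ and $q_r$.

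Before step $r$, the letter $p_r$ must reach slot $a_r$. This requires either that $a_r$ lie in a later block than $b_r$, or that they lie in the same block and $a_r\le b_r$. This relation between $a_r$ and $b_r$ is a total order on the slots, which gives triangularity. If $a=b$, every letter must move one slot at a time within its own block until it reaches the slot from which it is deleted. There is exactly one such run, so $f_a(w_a)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{many}]
We first count codes, giving weight $z^s$ to a code with $s$ breaks. Choose breaks at random: $0$ and $1$ are breaks, and each $r\ge2$ is a break independently with probability $z/(r+z)$. The total weight of all codes is
$$\frac z{z+1}\,P(M)\;\mathbb E\prod_{r\text{ not a break}}\frac{\rho(r)}r.$$
We have $\log(r/\rho(r))\le\sum_{\rho(r)<i\le r}2/i$. The probability that $l$ given numbers contain no break is at most $(M/(M+z))^l$. Hence
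$$\mathbb E\sum_{r\text{ not a break}}\log\frac r{\rho(r)}\le\sum_{i=2}^{M-1}\frac2i\sum_{l\ge1}\Big(\frac M{M+z}\Big)^l\le\frac{2M\log M}z.$$
By Jensen's inequality the total weight is at least $S/2$, where $S=P(M)\exp(-2M^{1/3}\log M)$. The codes with more than $m$ breaks have total weight at most
$$2^{-m}\prod_{r<M}(r+2z)\le2^{-m}M^zP(M)=o(S).$$
So Proposition~\ref{codes} gives $\sum_{s\le m}z^s\dim\cB(M-s,s)\ge S/3$.

Next we impose conjugation invariance. The operators $\ad_v$ make $T^{\otimes s}$ a left $T$-module, and $D_h(w\cdot\mu)=D_hw\cdot\mu+w\cdot D_h\mu$. Let $\cB^j(d,s)$ consist of the $f\in\cB(d,s)$ with $f(w\cdot\mu)=0$ for all $\mu$ and all words $w$ of length at least $j$. For any $f\in\cB(d,s)$, the form $\mu\otimes w\mapsto f(w\cdot\mu)$ belongs to $\cB(d,s+1)$. By Lemma~\ref{reduce}, the codimension of $\cB^{2m}(d,s)$ is therefore at most $\red_m(d,s+1)$. Lemma~\ref{count}, applied to $M+1$, gives
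$$\sum_{d+s=M}z^s\red_m(d,s+1)\le P(M)\exp(-3M^{1/3}\log M)=o(S).$$
Thus $\sum_{s\le m}z^s\dim\cB^{2m}(M-s,s)\ge S/4$. Since $P(M)\ge M!$, there are $s\le m$ and $d=M-s$ with
$$\log\dim\cB^{2m}(d,s)\ge\log M!-O(m\log M).$$

Write $\bar a\in V$ for the linear term of $a\in T$. For $f\in\cB^{j+1}(d,s)$ define a form on $s+j$ strands by
$$f'(\mu\otimes a_1\otimes\dots\otimes a_j)=f(\bar a_1\cdots\bar a_j\cdot\mu).$$
The elements $D_ha$ and $\ad_va$ have no linear term. For a word $w$ of length $j$ we have $f(w\cdot D_h\mu)=-f(D_hw\cdot\mu)=0$ and $f(w\cdot\ad_v\mu)=f(wv\cdot\mu)=0$. So $f'\in\cC(d,s+j)$. The kernel of $f\mapsto f'$ is $\cB^j(d,s)$, and $\cB^0(d,s)=0$. For $j<2m$, adding empty strands embeds $\cC(d,s+j)$ in $\cC(d,3m)$. Hence $\dim\cB^{2m}(d,s)\le2m\dim\cC(d,3m)$.
\end{proof}

\section{Invariants of a single loop}\label{single}

Let $\widehat T$ and $\widehat\cL$ be the completions, and let $\pi=\exp\widehat\cL$ be the group of group-like elements, which we think of as formal loops. By the Poincar\'e--Birkhoff--Witt theorem, the formula $f(y_1,\dots,y_s)=f(y_1\otimes\dots\otimes y_s)$ identifies continuous linear functions on the completion of $T^{\otimes s}$ with polynomial functions of $\log y_1,\dots,\log y_s$. A form lies in $\cB$ if and only if it is invariant under the automorphisms $\exp D_h$ of $\pi$. It lies in $\cC$ if and only if it is also invariant under simultaneous conjugation. So $\bigoplus_d\cC(d,s)$ is a graded integral domain. It contains $R=\bigoplus_dR_d$ as the functions of $y_1$ alone.

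Let $R_d^\pm\subset R_d$ be the subspace on which $f(y^{-1})=\pm f(y)$. Equivalently, reversing a word multiplies the value of $f$ by $\pm1$.

\begin{thm}\label{Rbig}
For both signs and all large $d$, we have $\log\dim R_d^\pm\ge\log d!-O(d^{2/3}\log^3d)$.
\end{thm}

We will deduce this from Theorem~\ref{many} by removing one strand at a time. Write $y=y_1$ and $\ell=\log y$. If $g(y_1,\dots,y_s,x)$ is a polynomial function on $\pi^{s+1}$, possibly vector valued, extend it linearly to $x\in\widehat T$ and put
$$\Big(\int g\Big)(y_1,\dots,y_s)=g(y_1,\dots,y_s,\ell\bullet\ell).$$
This is a formal sum over the self-intersections of $y$. It raises the number of letters by two and preserves $\Sp(V)$-equivariance. By Lemma~\ref{equiv} it preserves invariance under $\exp D_h$.

\begin{lem}\label{conj}
If $g$ is invariant under simultaneous conjugation and under $x\mapsto yx$ and $x\mapsto xy$, then $\int g$ is invariant under simultaneous conjugation.
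\end{lem}

\begin{proof}
As a function of $x$, $g$ vanishes on $(y-1)\widehat T+\widehat T(y-1)=\ell\widehat T+\widehat T\ell$. If $\ell'=\gamma\ell\gamma^{-1}$ with $\gamma\in\pi$, then \eqref{fox} gives $\ell'\bullet\ell'\equiv\gamma(\ell\bullet\ell)\gamma^{-1}$ modulo $\ell'\widehat T+\widehat T\ell'$.
\end{proof}

By a \emph{covariant} we mean a homogeneous $\Sp(V)$-equivariant polynomial map $c:\pi^s\to V$, compatible with inclusions of $V$ and invariant under all $\exp D_h$, such that $\bar y\wedge c$ is invariant under conjugation. Consider the alternating function
$$\Pf(a,b,c,c')=\omega(a,b)\omega(c,c')-\omega(a,c)\omega(b,c')+\omega(a,c')\omega(b,c).$$
If $c,c',c''$ are covariants, then $\omega(\bar y,c)$ and $\Pf(\bar y,c,c',c'')$ lie in $\cC$. Let $\nu=\omega(\bar y,\bar x)$. For odd $j\ge3$ and a covariant $c$ of $y$, put
$$v_j=\int\nu^{j-1}\,\bar x,\qquad J_j\,c=\int\nu^{j-2}\Pf(\bar y,v_3,\bar x,c)\,\bar x.$$
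These are covariants of $y$ by Lemma~\ref{conj}. The covariant $v_j$ involves $2j+1$ letters and is unchanged when $y$ is inverted. Hence
$$u=\omega(\bar y,v_3)\in R_4^-,\qquad u'=\Pf(\bar y,v_3,v_5,v_7)\in R_{17}^-.$$

\begin{lem}\label{span}
The forms $u$ and $u'$ are nonzero. If $\dim V=2r+2\ge4$, there are covariants $c_1,\dots,c_{2r}$ of $y$, each involving $O(\log(r+1))$ letters, such that $\bar y,v_3,c_1,\dots,c_{2r}$ is a basis of $V$ for some $y$ with $u(y)\ne0$.
\end{lem}

\begin{proof}
The image of $x\in\pi$ in the completed symmetric algebra is $\exp\bar x$. So $\mu_j=\int\bar x^j\in\Sym^jV$ is $j!$ times the part of degree $j$ of the image of $\ell\bullet\ell$. Start with
$$\ell=p_1+[q_1,p_2]+[q_1,[q_1,q_2]].$$
The word $q_1^3$ arises in $\ell\bullet\ell$ from $q_1p_2\bullet q_2q_1^2$ and from $q_1^2q_2\bullet(-p_2q_1)$. Its coefficient is $2$, and $u=12$. Therefore $V=\Q p_1\oplus\Q v_3\oplus W$, where $W$ is the orthogonal complement of $p_1$ and $v_3$. We write $c_W$ for the component of $c$ in $W$.

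Let $j\ge5$ be odd, $a_i\in V$ and $b\in W$. Adding $[a_1,[\dots[a_{j-1},[b,q_1]]\dots]]$ to $\ell$ changes neither $\bar y$ nor $\mu_i$ for $i<j$. Its two pairings with $p_1$ change $\mu_j$ by $-2\,j!\,a_1\cdots a_{j-1}b$. So, for $j=5,7,9$ in turn, we can prescribe the components of $\mu_j$ in $v_3^{j-1}W$ and in $v_3^{j-2}\Sym^2W$. The first of these is $(v_j)_W$ up to a nonzero factor. The second, under $\Sym^2W\cong\mathfrak{sp}(W)$, is up to a nonzero factor the operator
$$c_W\longmapsto(J_jc)_W=u\int\nu^{j-2}\,\omega(\bar x_W,c_W)\,\bar x_W.$$

Choose a symplectic basis $w_1,w_1',\dots,w_r,w_r'$ of $W$, and set $w_i=0$ for $i>r$. We can arrange that $(v_5)_W=w_1$ and $(v_7)_W=w_1'$, and that $J_5$, $J_7$ and $J_9$ take $w_i$ to $w_{2i}$, $w_{2i+1}$ and $w_i'$ respectively. Then $u'\ne0$. Moreover each basis vector of $W$ is the $W$-component of a covariant obtained from $v_5$ by at most $1+\log_2r$ of these three operations.
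\end{proof}

The monomials $u^{17}$ and $(u')^4$ have the same degree and opposite signs. So for all large $d$, both $R_d^+$ and $R_d^-$ contain a monomial in $u$ and $u'$. We call multiplication by such a monomial \emph{padding}. It is injective, and can raise the degree by any sufficiently large amount.

\begin{prop}\label{eliminate}
There is a constant $C_0$ such that, for $d\ge2$, $s\ge1$ and $d'\ge d+C_0\log d$,
$$\dim\cC(d',s)\ge\frac{\dim\cC(d,s+1)}{C_0\,d^3}.$$
\end{prop}

\begin{proof}
Call the last variable $x$. The substitutions $x\mapsto yx$ and $x\mapsto xy$ define commuting operators on $\cC(d,s+1)$. Each differs from the identity by an operator whose $(2d+1)$st power is zero. Their common fixed space thus has dimension at least $\dim\cC(d,s+1)/(2d+1)^2$. This space is preserved by $x\mapsto x^{-1}$. Take the larger eigenspace of this involution, and multiply it by $\nu$ if the eigenvalue is $-1$. We obtain a space $E$ of forms, all of degree $d$ or all of degree $d+1$, which are invariant under the three substitutions.

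For $f\in E$, the function $v_f=\int f\,\bar x$ is a covariant by Lemma~\ref{conj}. We claim that if $f\neq0$ and $\dim V=2d+6$, then $\bar y\wedge v_f$ is not identically zero. Write $V=V_0\oplus\langle p,q,p',q'\rangle$, where $p,q$ and $p',q'$ are symplectic pairs. Choose a point $(\exp\ell_0,y_2,\dots,y_s,x)$, using only letters from $V_0$, at which $f\ne0$. For scalars $\sigma$ and $\tau$ set
$$\ell=\ell_0+\sigma\,x[p',p]x^{-1}+\tau q.$$
Let $\partial$ be the derivation of $\widehat T$ which takes $p'$ to $1$ and the other basis vectors to $0$. It multiplies a group-like element by the $p'$-coordinate of its linear term. So the $p'$-coordinate of $v_f$ is $f(\exp\ell,y_2,\dots,y_s,\partial(\ell\bullet\ell))$. Since $\partial[p',p]=0$, formula \eqref{fox} gives
$$\partial(\ell\bullet\ell)=\sigma\tau(x+x^{-1})+O(\sigma^2).$$
The coefficient of $\sigma\tau$ in the $p'$-coordinate of $v_f$ is thus $2f(\exp\ell_0,y_2,\dots,y_s,x)\ne0$. On the other hand, $\bar y$ has no $p'$-coordinate and is nonzero when $\tau\ne0$. This proves the claim.

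The polynomial maps $\bar y\wedge v_f$, $u$ and $\det(\bar y,v_3,c_1,\dots,c_{2d+4})$ are all nonzero, so there is a point where none of them vanishes. At this point either $\omega(\bar y,v_f)\ne0$, or $v_f$ has a nonzero component in $\langle\bar y,v_3\rangle^\perp$. In the second case some $\Pf(\bar y,v_3,v_f,c_i)$ is nonzero. So the $2d+5$ linear maps
$$f\longmapsto\omega(\bar y,v_f),\qquad f\longmapsto\Pf(\bar y,v_3,v_f,c_i)$$
are jointly injective on $E$. Each raises the degree by $O(\log d)$. After padding they all take values in $\cC(d',s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Rbig}]
Apply Theorem~\ref{many} with $M=d-\lceil C_1d^{2/3}\log^2d\rceil$, so that $m=O(d^{2/3}\log d)$. Then apply Proposition~\ref{eliminate} $3m-1$ times. This raises the degree by $O(m\log d)$ and lowers the logarithm of the dimension by $O(m\log d)$. If the constant $C_1$ is large enough, we end in a degree which is smaller than $d$ by more than the minimum needed for padding. Take the larger eigenspace of inversion and pad it into $R_d^\pm$. It remains to note that $\log M!=\log d!-O(d^{2/3}\log^3d)$.
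\end{proof}

\section{Forested graphs}\label{upper}

The spine of Outer space is a contractible cube complex of dimension $2n-3$ \cite{CV}. Its basepointed version is contractible of dimension $2n-2$ \cite{HV}. We allow separating edges in both. A cube is a marked graph $G$ with a forest $\Phi$, and an orientation is a wedge product $\Omega$ of the edges of $\Phi$. If $\iota_e$ is the interior product with the coordinate function of $e$, the boundary is
$$\partial(G,\Phi,\Omega)=\sum_{e\in\Phi}\big((G,\Phi-e,\iota_e\Omega)-(G/e,\Phi/e,\iota_e\Omega)\big).$$
In a top cube, $\Phi$ is a spanning tree and $G$ is trivalent, apart from a bivalent basepoint in the second case.

Let a group act on one of these spines with finite stabilizers. Summing over the group identifies its rational chains with the invariant, possibly infinite, chains supported on finitely many orbits. The same holds with coefficients in any rational module. So a homology class in the dimension of the spine is an invariant function on oriented top cubes, supported on finitely many orbits, whose signed sum around each face of codimension one is zero.

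We need the translation between forests and Lie monomials from \cite{Ko,CoV}, which we give with explicit signs. A \emph{configuration} of degree $d$ is a family of Lie monomials in which each of $p_1,q_1,\dots,p_d,q_d$ occurs exactly once. Draw the monomials as rooted binary trees, and join the leaves $p_i$ and $q_i$ into a single edge, the $i$th chord. Every other edge is the \emph{stem} of a bracket, that is, the edge leading from that bracket towards the root. Give each root a symbol $\theta$. To the first letter of a monomial, assign the symbol of its root. For each bracket $[A,B]$, assign its stem to the first letter of $B$. This is a bijection from the letters to the roots and stems. Let $\Omega$ be the wedge product of the symbols assigned to $p_1,q_1,\dots,p_d,q_d$, in this order.

\begin{lem}\label{signs}
\begin{enumerate}
\item Renumbering the chords preserves $\Omega$. Exchanging $p_i$ with $q_i$, or $[A,B]$ with $[B,A]$, changes its sign.
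\item The three terms $[[A,B],C]$, $[[B,C],A]$, $[[C,A],B]$ of a Jacobi relation have the same $\Omega$, if we identify their inner stems and identify their outer stems.
\item Let $h$ be a labelled tree and $w$ a family of monomials, which together contain each of $p_1,q_1,\dots,p_{d+1},q_{d+1}$ once. Suppose that each chord between $h$ and $w$ has its $p$-end on $h$. Then the terms of $D_hw$, one for each such chord, have the same $\Omega$, if the stem made from that chord is always called $e$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) and (2) the assignment changes by an even permutation, a transposition or a $3$-cycle, as appropriate.

For (3), let $l_0,\dots,l_{j-1}$ be the leaves of $h$ and take two new symbols $\sigma,\tau$. Let $\kappa_i$ send $l_i$ to $\sigma$, $l_{i+1}$ to $\tau$, and the other leaves to their stems in $h_i$, the outermost stem being $e$. Form the wedge product over all $d+1$ chords, using $\kappa_i$ on $h$ and the usual assignment on $w$. If $l_i$ is joined to a letter of $w$, then in the corresponding term of $D_hw$ the leaf $l_{i+1}$ inherits the symbol of that letter. So our wedge product equals $-\sigma\wedge\tau\wedge\Omega$. It is thus enough to show that $\kappa_0$ and $\kappa_1$ differ by an even permutation.

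If two leaves other than $l_0,l_1$ share a vertex, replace them by a single leaf and use induction on $j$. Otherwise
$$h_0=[\dots[[l_1,l_2],l_3],\dots,l_{j-1}],\qquad h_1=[l_2,[l_3,\dots[l_{j-1},l_0]\dots]].$$
Let $e_1,\dots,e_{j-3}$ be the inner edges in order. Then $\kappa_0$ takes $l_0,\dots,l_{j-1}$ to $\sigma,\tau,e_1,\dots,e_{j-3},e$, and $\kappa_1$ takes $l_1,\dots,l_{j-1},l_0$ to $\sigma,\tau,e,e_1,\dots,e_{j-3}$. They differ by the product of a $j$-cycle and a $(j-2)$-cycle, which is even.
\end{proof}

\begin{prop}\label{upperbound}
For $n\ge2$ we have $b(n,0)\le t(n,1)$ and $o(n,0)\le t(n-1,2)$. For $n\ge0$ and $s\ge2$ we have $o(n,s)\le t(n+s-1,s)$.
\end{prop}

\begin{proof}
Symmetrization is an isomorphism $\Sym(\cL)\cong T$ which commutes with derivations of $\cL$ and with linear substitutions. So does the resulting projection $T\to\cL$.

A top cube for $\Aut(F_n)$ is described by a configuration of degree $n$ with a single monomial, whose outermost bracket is the basepoint. Orient it by dividing $\Omega$ by the root and the outermost stem. A cycle is then a function on such monomials. By Lemma~\ref{signs}, the faces obtained by collapsing an edge impose the Jacobi relations. The faces where the forest has an isolated vertex, joined by three edges to the component of the basepoint, impose vanishing on $D_hw$ for tripods $h$. Composing with $T\to\cL$, we obtain a form which satisfies the tripod relations and determines the cycle.

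For $\Out(F_n)$, use a monomial in $p_1,q_1,\dots,p_{n-1},q_{n-1},p_n$, and join its root to the leaf $p_n$. The stems other than the outermost one form a spanning tree, and every top cube arises in this way. Put the symbol of $p_n$ last in $\Omega$, and argue as before. We obtain a function on words, in which we regard $p_n$ as separating two strands.

For $O_n^s$ we use the contractible spine of Guirardel and Levitt associated to $\langle y_1\rangle*\dots*\langle y_s\rangle*F_n$; see \cite[Sections~4 and 5]{GL} and \cite[Section~3]{DSW}. Its vertices are marked graphs of groups $G$ of genus $n$, with $s$ special vertices carrying the groups $\langle y_j\rangle$. All other vertex and edge groups are trivial, and the ordinary vertices have valence at least three. Its cubes are pairs $(G,\Phi)$, where no component of the forest $\Phi$ contains two special vertices. Let $E_j$ be the set of half-edges at the $j$th special vertex. The stabilizer of a cube in $O_n^s$ is an extension of the finite group of automorphisms of $(G,\Phi)$ fixing the special vertices by the group of twists $\prod_j(\Z^{E_j}/\Z)$.

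Let $q$ be the rank of the group of twists and $v$ the number of ordinary vertices. There are $n+s+v-1$ edges, so
$$|\Phi|+q\le v+2(n+s+v-1)-3v-s=2n+s-2.$$
Equality holds exactly when the ordinary vertices are trivalent and $\Phi$ is maximal. Thus only such cubes contribute to total degree $2n+s-2$ in the equivariant homology spectral sequence, each through the top homology of its group of twists. The number $o(n,s)$ is at most the dimension of the kernel of $d^1$ in this total degree.

Such a cube is described by a configuration of degree $n+s-1$ whose monomials are rooted at the special vertices. Identify the root symbols with the basis vectors of the groups $\Z^{E_j}$. Dividing $\Omega$ by the $s$ diagonal vectors gives an orientation of the cube tensored with a top class of the group of twists. Weighting cubes by the reciprocals of the orders of their finite automorphism groups, we view an element of $\ker d^1$ as a function on configurations. We extend it by zero to those which give disconnected graphs.

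A face of either of the two kinds used above lies in exactly three contributing cubes, and these have the same group of twists as the face. So the function satisfies the Jacobi relations and vanishes on $D_hw$ for tripods $h$. Under $\Sym(\cL)^{\otimes s}\cong T^{\otimes s}$ it becomes a form satisfying the tripod relations.
\end{proof}

\section{Cycles in Outer space}\label{lower}

We now turn elements of $R_d$ into top cycles in the spine for $\Out(F_{d+1})$, which has dimension $2d-1$. Fix $f\in R_d$ and the conjugacy class $\gamma$ of a primitive element of $F_{d+1}$.

Let $G$ be a marked trivalent graph in which $\gamma$ is represented by an embedded oriented circle. Let $\Phi$ be a set of edges forming a spanning tree of $G/\gamma$. The $d$ remaining edges off the circle are chords. So we have a configuration of monomials $\ell_1,\dots,\ell_j$, rooted in this cyclic order along the circle. Write
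$$\Omega=(\theta_1+\dots+\theta_j)\wedge\Omega_0.$$
In $\Omega_0$, replace each $\theta_i$ by the edge of the circle leaving the $i$th root minus the edge entering it. This substitution kills $\sum\theta_i$, so the result does not depend on the choice of $\Omega_0$. It is a sum of oriented top cubes, whose trees consist of $\Phi$ and all but one edge of the circle. Denote it by $[G,\Omega_0]$, and put
$$Z_\gamma(f)=\sum_{G,\Phi}f(\ell_1\cdots\ell_j)\,[G,\Omega_0].$$
This is well defined by Lemma~\ref{signs}(1), and because $f$ is invariant under cyclic rotation of words.

\begin{lem}\label{cycle}
$Z_\gamma(f)$ is a cycle.
\end{lem}

\begin{proof}
The terms of the boundary in which an edge of the circle is removed from the forest cancel, because $\sum_{e\subset\gamma}\iota_e$ kills each $\theta_i$.

Removing an edge of $\Phi$ leaves a tree $h$ disjoint from the circle, and a product $w$ of monomials rooted on the circle. By Lemma~\ref{signs}(3), the total coefficient of such a face is $\pm f(D_hw)=0$.

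The terms in which an edge disjoint from the circle is collapsed cancel by Lemma~\ref{signs}(2) and the Jacobi identity.

In the remaining faces, two monomials $A$ and $B$ are rooted at the same point of the circle. The three expansions give $AB$, $BA$ and $[A,B]$, each with a new edge $e$. Identify the root symbol $\theta$ of $[A,B]$ with $\theta_A+\theta_B$. In the three cases, the first letters of $A$ and $B$ contribute to $\Omega$ the factors
$$\theta\wedge\theta_B,\qquad-\theta\wedge\theta_A,\qquad\theta\wedge e,$$
and the other factors agree. After the substitution, $e$ occurs only in the second factor of each product, with coefficients $-1$, $-1$ and $1$. The total coefficient is $\pm f(\cdots(-AB+BA+[A,B])\cdots)=0$.
\end{proof}

A diagram $w$ on one strand determines a top cube $Q_w$, with any choice of marking. Its spanning tree is the strand, which is closed up to an oriented circle $\gamma_0$ by one more edge $e_0$. Orient $Q_w$ by its term in $\Omega_0$. Then $Z_{\gamma_0}(f)$ has coefficient $f(w)$ on $Q_w$. Reversing the circle reverses $w$ and negates the $2d-1$ factors of $\Omega_0$. So for $f\in R_d^\pm$, the chain $Z_{\gamma_0^{-1}}(f)$ has coefficient $\mp f(w)$. In general, $Q_w$ can occur in $Z_\gamma(f)$ only if $\gamma$ is the fundamental cycle of $e_0$ or of a chord, with one of its two orientations.

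\begin{prop}\label{autlower}
For $d\ge1$ we have $o(d,1)\ge\dim R_d$ and $b(d+1,0)\ge\dim R_d^+$.
\end{prop}

\begin{proof}
The cycle $Z_{y_1}(f)$ is invariant under $O_d^1$ and is supported on finitely many orbits. Its coefficients include all the values $f(w)$. This gives the first inequality.

The locally finite sum $\sum_\gamma Z_\gamma(f)\otimes[\gamma]$ is an $\Out(F_{d+1})$-invariant cycle with coefficients in $H=H_1(F_{d+1};\Q)$. The fundamental cycles of $Q_w$ form a basis of $H$. If $f\in R_d^+$, the coefficient of $Q_w\otimes[\gamma_0]$ is $2f(w)$. Now use Proposition~\ref{compare}(1).
\end{proof}

For $\Out(F_{d+1})$ with constant coefficients we use the invariant cycle $Z(f)=\sum_\gamma Z_\gamma(f)$. Here we must prevent cancellation between different circles. Let $I_m\subset T$ be the ideal generated by the elements $\ad_v^m(v')$ with $v,v'\in V$ and $\omega(v,v')=0$. Let $R^{(m)}\subset R$ consist of the forms which vanish on $I_m$. The generators of $I_m$ are primitive, so $R^{(m)}$ is a subalgebra. It contains $u$ and $u'$ when $m\ge34$, for reasons of degree.

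\begin{lem}\label{detect}
If $f\in R_d^-\cap R^{(m)}$ is a nonzero multiple of $u^{2m}$ in $R$, then $Z(f)\ne0$.
\end{lem}

\begin{proof}
Consider $f(\exp(\lambda v)y)$ as a polynomial in $\lambda$, whose coefficients are polynomial functions of $v\in V$ and $y\in\pi$. Its degree is additive under products of forms, and it is positive for $u$. So for $f$ it is at least $2m$. By cyclic invariance, $f(v^mw'v^m)\ne0$ for some $v$ and some word $w'$. Only contractions pairing each $v$ with a letter of $w'$ contribute to this value. Hence there is a diagram
$$w=p_1\cdots p_m\,w''\,p_{m+1}\cdots p_{2m}\qquad\text{with}\qquad\sum_\sigma f(\sigma w)\ne0,$$
where $\sigma$ runs over the permutations of $p_1,\dots,p_{2m}$. (For the chords numbered $m+1,\dots,2m$, we have exchanged the names of the two ends.)

Add up the coefficients of $Z(f)$ on the cubes $Q_{\sigma w}$. The circles $\gamma_0^{\pm1}$ contribute $2\sum_\sigma f(\sigma w)$. We show that the fundamental cycle of any fixed chord contributes zero. One of the two groups of $m$ letters at the ends of the strand contains no end of this chord. Take the left group if possible, and the right group otherwise. This group lies off the fundamental cycle. Together with the adjacent end $p_0$ of $e_0$, it forms a submonomial
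$$[p_{i_m},[\dots[p_{i_1},p_0]\dots]].$$
Permuting the letters of the group multiplies both the orientation of $Q_{\sigma w}$ and the $\Omega_0$ of this circle by the sign of the permutation. So the sum over these permutations replaces the submonomial by its symmetrization in $p_{i_1},\dots,p_{i_m}$. By polarization this lies in $I_m$, on which $f$ vanishes.
\end{proof}

\begin{prop}\label{outlower}
For large $n$ we have $\log o(n,0)\ge\log n!-O(n^{2/3}\log^3n)$.
\end{prop}

\begin{proof}
By cyclic invariance, $f\in R_d$ lies in $R^{(m)}$ if $f(w\,\ad_v^mv')=0$ for all words $w$ and all orthogonal $v,v'$. In this expression each $v$ and $v'$ must be contracted with a letter of $w$. So it suffices to take $v=p_1$ and $v'=p_2$, with $w$ consisting of $m$ copies of $q_1$, one copy of $q_2$, and $d-m-1$ further chords.

The letters $q_1$ and $q_2$ cut $w$ into $m+2$ strands. For each of their $m+1$ possible orders, we get a form on these strands which satisfies the tripod relations. By \eqref{t2}, the codimension of $R_d\cap R^{(m)}$ in $R_d$ is at most
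$$(m+1)\,t(d-m-1,m+2)\le d!\,\exp\big(-\tfrac m2\log d+O(\sqrt d\log d)\big).$$
Take $m=\lceil C_2n^{2/3}\log^2n\rceil$ and $d=n-1-9m$. If the constant $C_2$ is large enough, Theorem~\ref{Rbig} shows that $R_d^+\cap R^{(m)}$ has at least half the dimension of $R_d^+$. Multiply this space by $u^{2m}\in R_{8m}^+$, and pad it into $R_{n-1}^-$. By Lemma~\ref{detect}, $Z$ is injective on the result. Since $\log d!=\log n!-O(m\log n)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $k\ge1$, Propositions~\ref{compare} and \ref{upperbound} give $b(n,k)\le o(n,k+1)\le t(N,k+1)$. We also have $b(n,0)\le t(n,1)$ and $o(n,0)\le t(n-1,2)$. All the upper bounds now follow from \eqref{t1}.

The lower bound in (2) is Proposition~\ref{outlower}. For $k\le1$, the lower bound in (1) follows from Proposition~\ref{autlower}, Theorem~\ref{Rbig} and the inequality $b(n,1)\ge o(n,1)$. For $k\ge2$, iterating Proposition~\ref{compare}(2) gives $b(n,k)\ge k!\,o(n,2)$. Here $o(n,2)\ge1$ for all $n$, and $o(n,2)\ge o(n,1)\ge\dim R_n$ for $n\ge1$. Hence
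$$\log b(n,k)\ge\log(n!\,k!)-O(N^{2/3}\log^3N).$$
Finally, $\log N!-\log(n!\,k!)=\log\binom Nk\le k\log(\mathrm eN/k)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} L. Bartholdi, \emph{The rational homology of the outer automorphism group of $F_7$}, New York J. Math. 22 (2016) 191--197.

\bibitem{BV} M. Borinsky and K. Vogtmann, \emph{The Euler characteristic of the moduli space of graphs}, Adv. Math. 432 (2023) 109290.

\bibitem{BW} S. Brun and T. Willwacher, \emph{Graph homology computations}, arXiv:2307.12668.

\bibitem{BCV} K.-U. Bux, R. Charney and K. Vogtmann, \emph{Automorphisms of two-dimensional RAAGs and partially symmetric automorphisms of free groups}, Groups Geom. Dyn. 3 (2009) 541--554.

\bibitem{CFP} T. Church, B. Farb and A. Putman, \emph{The rational cohomology of the mapping class group vanishes in its virtual cohomological dimension}, Int. Math. Res. Not. (2012) 5025--5030.

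\bibitem{CL} A. Claesson and S. Linusson, \emph{$n!$ matchings, $n!$ posets}, Proc. Amer. Math. Soc. 139 (2011) 435--449.

\bibitem{CHKV} J. Conant, A. Hatcher, M. Kassabov and K. Vogtmann, \emph{Assembling homology classes in automorphism groups of free groups}, Comment. Math. Helv. 91 (2016) 751--806.

\bibitem{CoV} J. Conant and K. Vogtmann, \emph{On a theorem of Kontsevich}, Algebr. Geom. Topol. 3 (2003) 1167--1224.

\bibitem{CV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986) 91--119.

\bibitem{DSW} M. B. Day, A. W. Sale and R. D. Wade, \emph{Calculating the virtual cohomological dimension of the automorphism group of a RAAG}, Bull. Lond. Math. Soc. 53 (2021), arXiv:1909.03086.

\bibitem{ES} N. Enomoto and T. Satoh, \emph{New series in the Johnson cokernels of the mapping class groups of surfaces}, Algebr. Geom. Topol. 14 (2014) 627--669.

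\bibitem{GVW} M. Grego, T. V\'itek and T. Willwacher, \emph{The homology of $\Out(F_8)$ and $\Aut(F_7)$}, arXiv:2609.30872.

\bibitem{GL} V. Guirardel and G. Levitt, \emph{The outer space of a free product}, Proc. Lond. Math. Soc. (3) 94 (2007) 695--714.

\bibitem{HV} A. Hatcher and K. Vogtmann, \emph{Cerf theory for graphs}, J. London Math. Soc. (2) 58 (1998) 633--655.

\bibitem{JMM} C. A. Jensen, J. McCammond and J. Meier, \emph{The integral cohomology of the group of loops}, Geom. Topol. 10 (2006) 759--784.

\bibitem{JW} C. A. Jensen and N. Wahl, \emph{Automorphisms of free groups with boundaries}, Algebr. Geom. Topol. 4 (2004) 543--569.

\bibitem{Ko} M. Kontsevich, \emph{Formal (non)commutative symplectic geometry}, in: The Gelfand Mathematical Seminars, 1990--1992, Birkh\"auser, 1993, 173--187.

\bibitem{MT} G. Massuyeau and V. Turaev, \emph{Fox pairings and generalized Dehn twists}, Ann. Inst. Fourier 63 (2013) 2403--2456.

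\bibitem{MSS1} S. Morita, T. Sakasai and M. Suzuki, \emph{Abelianizations of derivation Lie algebras of the free associative algebra and the free Lie algebra}, Duke Math. J. 162 (2013) 965--1002.

\bibitem{MSS2} S. Morita, T. Sakasai and M. Suzuki, \emph{An abelian quotient of the symplectic derivation Lie algebra of the free Lie algebra}, arXiv:1608.07645.

\bibitem{Tu} V. Turaev, \emph{Virtual strings}, Ann. Inst. Fourier 54 (2004) 2455--2525.

\end{thebibliography}
\end{document}
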